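\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\hdet}{hdet}
\DeclareMathOperator{\rann}{r.ann}
\DeclareMathOperator{\len}{length}
\newcommand{\Bo}{B^{\circ}}
\newcommand{\So}{S^{\circ}}
\newcommand{\Ro}{R^{\circ}}
\newcommand{\Ao}{A^{\circ}}

\begin{document}

\title[The Auslander theorem for regular algebras]
{The Auslander theorem for all noetherian Artin--Schelter regular algebras}
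\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a semisimple Hopf algebra $H$ act homogeneously and inner faithfully on a
noetherian Artin--Schelter regular algebra $R$ over any field. We prove that
$R\#H\to\End_{R^H}(R)$ is an isomorphism if and only if the semi-invariants
of the homological determinant have no common divisor. In particular it is an
isomorphism when the homological determinant is trivial, as conjectured by
Chan, Kirkman, Walton and Zhang. No PI, Koszul, Cohen--Macaulay or Auslander
condition is assumed. On the way we prove that every noetherian twisted
Calabi--Yau algebra is a finite product of prime rings, and that every
noetherian Artin--Schelter regular algebra is a domain and a maximal order.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is an arbitrary field and ``noetherian'' means left and right
noetherian. A connected graded algebra $R$ is \emph{Artin--Schelter (AS)
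regular} if it has finite global dimension $n$ and, on both sides,
$\Ext^i_R(k,R)$ is zero for $i\ne n$ and one-dimensional for $i=n$. We do not
assume that $R$ is generated in degree one.

Let $H$ be a semisimple Hopf algebra acting on $R$. Let $e\in H$ be the
integral with $\varepsilon(e)=1$. The \emph{Auslander map} is
\[
\varphi\colon R\#H\longrightarrow \End(R_{R^H}),\qquad
\varphi(r\#h)(s)=r\,(h\cdot s).
\]
Auslander \cite{Au} proved that $\varphi$ is bijective for a finite linear
group without pseudo-reflections acting on a polynomial ring. The action is
\emph{inner faithful} if no nonzero Hopf ideal annihilates $R$. It is
\emph{homologically small} \cite{BHZ1} if the right $R$-module $M=(R\#H)/(e)$
satisfies $\Hom(M,R)=\Ext^1(M,R)=0$. A homogeneous action on an AS regular
algebra has a \emph{homological determinant} $\hdet\colon H\to k$ \cite{KKZ},
which is called trivial if it equals $\varepsilon$.

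\subsection*{Previous results}
Bao, He and Zhang proved that $\varphi$ is bijective if and only if the action
is homologically small, for two classes of noetherian algebras of dimension at
least two. The first consists of local or connected graded PI algebras of
finite injective dimension \cite[Theorem 0.2]{BHZ1}. The second consists of
Cohen--Macaulay AS regular algebras \cite[Theorem 0.3]{BHZ2}. They asked for a
version of the first result without the PI hypothesis
\cite[Question 0.3]{BHZ1}.

These theorems do not say which actions are homologically small. Chan, Kirkman,
Walton and Zhang conjectured that $\varphi$ is bijective for every homogeneous
inner faithful action with trivial homological determinant on a noetherian AS
regular algebra \cite[Conjecture 0.2]{CKWZ}. The Cohen--Macaulay case is
\cite[Conjecture 0.4]{BHZ2}. The conjecture was proved in dimension two
\cite{CKWZ}, for several explicit families \cite{BHZ1,BHZ2,CKZ,GKMW}, and for
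group actions and coactions on PI algebras \cite{Zhu}. The strongest results
we know are those of Li and Zhu \cite[Theorems 1.2 and 1.4]{LZ}. They prove the
conjecture in characteristic zero when
\begin{itemize}
\item $R$ is PI (in which case they also show that $R\#H$ is prime), or
\item $R$ is Koszul and Cohen--Macaulay, and $H$ is a group algebra.
\end{itemize}

One obstacle in general is that a noetherian AS regular algebra was not known
to be a domain. This long-standing conjecture is recalled, for instance, in
\cite{Cr}. It was known when the global and Gelfand--Kirillov dimensions agree
and are at most four \cite{ATV}, for Auslander regular algebras \cite{Le}, and
for PI algebras \cite{SZ}. Stafford \cite{St} proved the maximal order property
for Auslander regular Cohen--Macaulay connected graded algebras.

\subsection*{New results}
For a character $\chi$ of $H$ put
\[
R^\chi=\{r\in R: h\cdot r=\chi(h)r\text{ for all }h\in H\},
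\]
and let $\chi^{-1}$ denote the convolution inverse of $\chi$.

\begin{thmx}\label{A}
Let $R$ be a noetherian AS regular algebra. Let $H$ be a semisimple Hopf
algebra acting on $R$ homogeneously and inner faithfully. Then $R$ is a domain,
$R\#H$ is prime, and $\varphi$ is injective. Let $\delta$ be either $\hdet$ or
$\hdet^{-1}$. The following are equivalent.
\begin{enumerate}
\item The Auslander map $\varphi$ is an isomorphism.
\item The action is homologically small.
\item The map $R\to\Hom(R_{R^H},R^H)$, $r\mapsto(s\mapsto e\cdot(rs))$, is
bijective.
\item The elements of $R^\delta$ have no common divisor, in this sense: if $q$
lies in the quotient division ring of $R$ and $qR^\delta\subseteq R$, then
$q\in R$.
\end{enumerate}
In particular, $R\#H\cong\End(R_{R^H})$ whenever $\hdet$ is trivial.
\end{thmx}

This proves \cite[Conjecture 0.2]{CKWZ} and \cite[Conjecture 0.4]{BHZ2} in
full, in every characteristic. Condition (4) also covers nontrivial $\hdet$,
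and it recovers Auslander's theorem. Indeed, for a finite linear group of order
invertible in $k$, the $\det$-semi-invariants all vanish on the mirror of any
pseudo-reflection, while they do not all vanish at a point with trivial
stabilizer.

\begin{thmx}\label{B}
Every noetherian AS regular algebra is a domain and a maximal order in its
quotient division ring.
\end{thmx}

Both theorems come from results that need no grading and no growth condition.
Write $\Bo$ for the opposite of an algebra $B$, and $B^{\mathrm{en}}=B\otimes\Bo$.
Then $B$ is \emph{twisted Calabi--Yau} of dimension $n$ if it has a finite
resolution by finitely generated projective bimodules and
$\RHom_{B^{\mathrm{en}}}(B,B^{\mathrm{en}})\cong U[-n]$ for an invertible
bimodule $U$. It is \emph{skew Calabi--Yau} if $U\cong{}^1B^\mu$ for an
automorphism $\mu$, called a Nakayama automorphism. It is \emph{Calabi--Yau} if
$U\cong B$. For an ideal $I$, define the ideal $\nu I$ by $UI=(\nu I)U$. In the
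skew case $\nu I=\mu(I)$.

\begin{thmx}\label{C}
Let $B$ be a noetherian twisted Calabi--Yau algebra.
\begin{enumerate}
\item $B$ is a finite direct product of prime rings.
\item If $B$ is Calabi--Yau, these prime rings are maximal orders.
\item If $B$ is prime and $e\neq0$ is an idempotent with $\nu(BeB)=BeB$, then
the natural map $B\to\End(Be_{\,eBe})$ is an isomorphism.
\end{enumerate}
\end{thmx}

\subsection*{Method}
The key step is Proposition~\ref{purity}: for a prime ideal $P$, the complex
$\RHom(B/P,B)$ has cohomology in at most one degree $h$ over the Goldie
quotient ring of $B/P$. Thus $B$ behaves at $P$ like a ring of global dimension
$h$, even though it may have no localization at $P$. The case $h=0$ gives
semiprimeness, and the case $h=1$ gives the remaining results.

The idea of localizing a dualizing complex at a Goldie quotient ring comes from
Yekutieli and Zhang \cite{YZ}. The left--right symmetry of torsion that this
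requires is deduced here from a form of Van den Bergh duality \cite{VdB}.
Theorem~\ref{C}(1) is modelled on the structure theory of homologically
homogeneous rings \cite{BH,SZ}.

\subsection*{Conventions and quoted results}
We write $\Hom_B$ for left modules and $\Hom_{\Bo}$ for right modules.
Bimodules are $k$-central. We use Goldie theory \cite{MR} and the basic theory
of finite-dimensional Hopf algebras \cite{Mo} freely. We also use the following
result of Reyes, Rogalski and Zhang.

\begin{theorem}[{\cite[Lemma 1.2, Theorems 0.2 and 4.1]{RRZ}}]\label{rrz}
A noetherian AS regular algebra $R$ is skew Calabi--Yau. If a semisimple Hopf
algebra $H$ acts homogeneously on $R$, then $R\#H$ is skew Calabi--Yau with
Nakayama automorphism $\mu_R\#(\mu_H\circ\Xi)$. Here $\mu_R,\mu_H$ are Nakayama
automorphisms of $R,H$, and $\Xi(h)=\sum\hdet(h_1)h_2$.
\end{theorem}

\section{Left--right symmetry}

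In Sections 2--4, $B$ is a noetherian twisted Calabi--Yau algebra. Tensoring
the bimodule resolution of $B$ with a module shows that $B$ has finite left and
right global dimension. The algebra $\Bo$ is also twisted Calabi--Yau.

The functor $\Theta(M)=U\otimes_BM\otimes_BU^{-1}$ is a monoidal
autoequivalence of the category of bimodules. It carries the inclusion
$I\subseteq B$ of an ideal to $\nu I\subseteq B$. So $\nu$ is an automorphism
of the lattice of ideals and preserves products. In particular, $\nu$ permutes
the prime ideals and the minimal primes. Since $MI=0$ if and only if
$M\otimes_BI\to M$ is zero, right annihilators satisfy
\begin{equation}\label{ann}
\rann\Theta(M)=\nu(\rann M).
\end{equation}
Also, $\Theta$ commutes with $\Hom_{\Bo}(-,-)$, because $\Hom_{\Bo}(N,-)$ is
right adjoint to $-\otimes_BN$. In the skew case, which suffices for
Theorems~\ref{A} and~\ref{B}, $\Theta$ just twists both actions by $\mu^{-1}$.

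\begin{proposition}\label{sym}
For every ideal $I$ there is an isomorphism
\[
\RHom_{\Bo}(B/I,B)\cong\RHom_B(B/\nu I,B)
\]
in the derived category of $B$-bimodules. Hence each $\Ext^i_{\Bo}(B/I,B)$ is a
$(B/\nu I,B/I)$-bimodule, finitely generated on both sides.
\end{proposition}

\begin{proof}
Let $M$ be a bimodule that is finitely generated on both sides. Let $G\to M$ be
a projective bimodule resolution. Let $L\to B$ be a finite resolution by
finitely generated projective bimodules. Then $L\otimes_BG$ is again a
projective bimodule resolution of $M$. Put $Z=\Hom_{\Bo}(G,B)$, which represents
$\RHom_{\Bo}(M,B)$. Since $M_B$ is finitely generated and $B$ is noetherian, the
natural map $B\otimes Z\to\Hom_{\Bo}(G,B\otimes B)$ is a quasi-isomorphism.
Therefore
\begin{align*}
\Hom_{B^{\mathrm{en}}}(L\otimes_BG,B\otimes B)
&\cong\Hom_{B^{\mathrm{en}}}\bigl(L,\Hom_{\Bo}(G,B\otimes B)\bigr)\\
&\simeq\Hom_{B^{\mathrm{en}}}(L,B\otimes Z)\\
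&\cong Z\otimes_B\Hom_{B^{\mathrm{en}}}(L,B\otimes B).
\end{align*}
Here $\Hom_{B^{\mathrm{en}}}$ uses the outer actions, and all the maps respect
the inner actions. The complex $\Hom_{B^{\mathrm{en}}}(L,B\otimes B)$ is a
bounded complex of projective bimodules representing $U[-n]$. This computation
and its mirror image give
\[
\RHom_{\Bo}(M,B)\otimes_BU\cong\RHom_{B^{\mathrm{en}}}(M,B^{\mathrm{en}})[n]
\cong U\otimes_B\RHom_B(M,B).
\]
Take $M=U/UI\cong U\otimes_B(B/I)\cong(B/\nu I)\otimes_BU$. By adjunction,
\begin{align*}
\RHom_{\Bo}(M,B)&\cong\RHom_{\Bo}(B/I,B)\otimes_BU^{-1},\\
\RHom_B(M,B)&\cong U^{-1}\otimes_B\RHom_B(B/\nu I,B).
\end{align*}
The stated isomorphism follows. The cohomology of its left side is finitely
generated on the left and killed by $I$ on the right. The cohomology of its
right side is finitely generated on the right and killed by $\nu I$ on the
left.
\end{proof}

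\section{Generic purity}

Fix a prime ideal $P$ of $B$. Put $S=B/P$ and $S'=B/\nu P$, and let $K$ and $K'$
be their simple artinian quotient rings. Put
\[
D^i=\Ext^i_{\Bo}(S,B)\cong\Ext^i_B(S',B),\qquad V^i=D^i\otimes_SK.
\]
By Proposition~\ref{sym}, $D^i$ is an $(S',S)$-bimodule, finitely generated on
both sides. It is zero for large $i$.

\begin{lemma}\label{torsion}
Regular elements of $S'$ act bijectively on each $V^i$. The kernel and cokernel
of $D^i\to V^i$ are torsion left $S'$-modules.
\end{lemma}

\begin{proof}
We start with an observation. Let $V$ be an $(S',K)$-bimodule of finite length
over $K$, with $\Hom_{S'}(S'/\mathfrak a,V)=0$ for all nonzero ideals
$\mathfrak a$ of $S'$. The left torsion submodule of $V$ is a finitely generated
$K$-submodule. By the Ore condition it is killed by a single regular element,
hence by a nonzero ideal, so it is zero. Regular elements of $S'$ therefore act
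injectively on $V$, and so bijectively by finite length. Thus $V$ is a left
$K'$-module. Every nonzero ideal $\mathfrak a$ contains a regular element, so
\begin{equation}\label{van}
\Ext^p_{S'}(S'/\mathfrak a,V)\cong
\Ext^p_{K'}(K'\otimes_{S'}S'/\mathfrak a,V)=0\qquad\text{for all }p.
\end{equation}

Every nonzero ideal of $S'$ has the form $\nu I/\nu P$ with $I\supsetneq P$.
For such an $I$, consider the change of rings spectral sequence of right
$B$-modules
\[
E_2^{pq}=\Ext^p_{S'}(B/\nu I,D^q)\Longrightarrow\Ext_B^{p+q}(B/\nu I,B).
\]
All terms from the second page on are right $S$-modules. The abutment is killed
on the right by $I$, by Proposition~\ref{sym}, and $I/P$ contains a regular
element of $S$. Apply the exact functor $-\otimes_SK$ to the pages. Since
$B/\nu I$ has a resolution by finitely generated free $S'$-modules, we obtain a
first quadrant spectral sequence with
\[
E_2^{pq}=\Ext^p_{S'}(B/\nu I,V^q),\qquad E_\infty=0.
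\]
Suppose inductively that $V^j$ is a left $K'$-module for all $j<q$. By
\eqref{van}, the rows below row $q$ vanish. Hence
$\Hom_{S'}(B/\nu I,V^q)=E_\infty^{0q}=0$ for every $I\supsetneq P$. By the
observation, $V^q$ is a left $K'$-module. This proves the first assertion.

The mirror argument uses
$\Ext^p_{\So}(B/I,D^q)\Rightarrow\Ext^{p+q}_{\Bo}(B/I,B)$, whose abutment is
killed on the left by $\nu I$. It shows that $K'\otimes_{S'}D^i$ is a right
$K$-module. Therefore both natural maps
\[
D^i\otimes_SK\longrightarrow K'\otimes_{S'}D^i\otimes_SK
\longleftarrow K'\otimes_{S'}D^i
\]
are bijective. They identify $D^i\to V^i$ with the left localization map
$D^i\to K'\otimes_{S'}D^i$, whose kernel and cokernel are torsion.
\end{proof}

\begin{proposition}\label{purity}
There is at most one $i$ with $V^i\ne0$.
\end{proposition}

\begin{proof}
Let $B\to J$ be an injective bimodule resolution. Its terms are also injective
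as right $B$-modules. Put $X=\Hom_{\Bo}(S,J)$. This is a complex of
$(B,S)$-bimodules with cohomology $D^i$. By adjunction and
Proposition~\ref{sym},
\[
\RHom_{\So}(X,X)\cong\RHom_{\Bo}(X,B)\cong
\RHom_{\Bo}\bigl(\RHom_B(S',B),B\bigr)\cong S'.
\]
The last step holds because ${}_BS'$ has a finite resolution by finitely
generated projectives. For a complex $W$ of $(B,S)$-bimodules put
\[
\Gamma^i(W)=\Hom_{\mathsf D(\So)}(X,W[i]),
\]
where $\mathsf D(\So)$ is the derived category of right $S$-modules. This is a
left $B$-module through $W$. We have just shown that $\Gamma^i(X)=0$ for
$i\ne0$.

Let $\Sigma\subseteq B$ be the set of elements that are regular modulo $\nu P$.
Call a left $B$-module \emph{$\Sigma$-torsion} if each of its elements is killed
by an element of $\Sigma$. As $\Sigma$ is multiplicatively closed, this class is
closed under submodules, quotients and extensions. No Ore condition in $B$ is
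needed for this.

Let $Y=X\otimes_SK$, and let $Z$ be the cone of $X\to Y$. The cohomology of $Z$
is bounded, and it is $\Sigma$-torsion by Lemma~\ref{torsion}. In
$\mathsf D(\So)$, the complex $X$ is isomorphic to a bounded above complex of
finitely generated free modules. So for a single $(B,S)$-bimodule $W$, the left
module $\Gamma^i(W)$ is a subquotient of a finite direct sum of copies of $W$.
Using the truncations of $Z$, we conclude that every $\Gamma^i(Z)$ is
$\Sigma$-torsion.

Let $i\neq0$. Since $\Gamma^i(X)=0$, the module $\Gamma^i(Y)$ embeds in
$\Gamma^i(Z)$, so it is $\Sigma$-torsion. On the other hand, each element of
$\Sigma$ acts on $Y$ as a quasi-isomorphism, by Lemma~\ref{torsion}, and so acts
bijectively on $\Gamma^i(Y)$. Hence $\Gamma^i(Y)=0$. Since $K$ is flat over $S$
and semisimple,
\[
0=\Gamma^i(Y)\cong\Hom_{\mathsf D(K^\circ)}(Y,Y[i])
\cong\bigoplus_j\Hom_{K^\circ}(V^j,V^{j+i}).
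\]
Between any two nonzero modules over the simple artinian ring $K$ there is a
nonzero map. So at most one $V^j$ is nonzero.
\end{proof}

For a right $B$-module $M$, define the right $K$-module
\[
F_P^i(M)=\Ext^i_{\Bo}(B/P,M)\otimes_SK.
\]
These functors take short exact sequences to long exact sequences, and
$F^i_P(B)=V^i$. If $M$ is finitely generated then $F^i_P(M)$ has finite length,
by induction on the projective dimension of $M$.

\begin{corollary}\label{rex}
Suppose that $F^h_P(B)\ne0$.
\begin{enumerate}
\item On finitely generated modules, $F_P^i=0$ for $i>h$, and $F^h_P$ is right
exact.
\item Let $C$ be a right ideal. Suppose that for every $c\in C$ the map
$B\to C$, $b\mapsto cb$, induces zero on $F^h_P$. Then $F^h_P(C)=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) For $i>h$ we have $F_P^i(B)=0$ by Proposition~\ref{purity}. So an exact
sequence $0\to M'\to B^r\to M\to0$ gives an injection
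$F^i_P(M)\to F^{i+1}_P(M')$. Since $B$ has finite global dimension, descending
induction on $i$ proves the vanishing. Right exactness follows.

(2) Apply (1) to a surjection $B^r\to C$.
\end{proof}

The following standard lemma supplies the primes to which we apply this.

\begin{lemma}\label{ass}
Let $M\ne0$ be a bimodule that is finitely generated on the left. Then
$F^0_P(M)\neq0$ for some prime $P\supseteq\rann M$.
\end{lemma}

\begin{proof}
Choose $P$ maximal among the right annihilators of nonzero sub-bimodules. Then
$P$ is prime, and $M_0=\{m\in M:mP=0\}\cong\Hom_{\Bo}(B/P,M)$ is a nonzero
sub-bimodule. The right $B/P$-torsion submodule of $M_0$ is a sub-bimodule,
finitely generated on the left. It is therefore killed by a single regular
element of $B/P$, and so it is zero by the maximality of $P$. Thus $M_0$ embeds
in $F^0_P(M)$.
\end{proof}

\section{The structure of noetherian twisted Calabi--Yau algebras}

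\begin{proposition}\label{semiprime}
$B$ is semiprime.
\end{proposition}

\begin{proof}
Suppose that the prime radical $N$ is nonzero. By Lemma~\ref{ass} there is a
prime $P$ with $F_P^0(N)\ne0$. Then $F^0_P(B)\ne0$ as well. By
Proposition~\ref{sym}, the ideal $\Hom_{\Bo}(B/P,B)=\{b:bP=0\}$ is killed on the
left by the prime $\nu P$, hence by $N$. So for each $c\in N$ the map $B\to N$,
$b\mapsto cb$, induces zero on $F^0_P$. Corollary~\ref{rex}(2) gives
$F^0_P(N)=0$, a contradiction.
\end{proof}

Let $Q$ be the semisimple quotient ring of $B$. Call an ideal \emph{regular} if
it contains a regular element, or equivalently if it lies in no minimal prime.
This property is preserved by $\nu^{\pm1}$. For a regular ideal $I$ put
\begin{align*}
I^*&=\{q\in Q:qI\subseteq B\}\cong\Hom_{\Bo}(I,B),\\
O(I)&=\{q\in Q:qI\subseteq I\}\cong\Hom_{\Bo}(I,I).
\end{align*}
Since $(B/I)\otimes_BQ=0$, we have $\Ext^i_{\Bo}(B/I,Q)=0$ for all $i$. So for
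every right submodule $M\subseteq Q$,
\begin{equation}\label{ext1}
\Ext^1_{\Bo}(B/I,M)\cong\Hom_{\Bo}(B/I,Q/M)=\{q\in Q:qI\subseteq M\}/M.
\end{equation}
This is natural for maps $M\to M'$ given by left multiplication. In particular
$I^*/B\cong\Ext^1_{\Bo}(B/I,B)$. Likewise
$\{q:(\nu I)q\subseteq B\}/B\cong\Ext^1_B(B/\nu I,B)$. By Proposition~\ref{sym},
the first of these bimodules is killed on the left by $\nu I$, and the second is
killed on the right by $I$. Hence
\begin{equation}\label{star}
I^*=\{q\in Q:(\nu I)q\subseteq B\}.
\end{equation}
Finally, $I^*/B$ and $O(I)/B$ are the cokernels of the canonical maps from $B$
to $\Hom_{\Bo}(I,B)$ and $\Hom_{\Bo}(I,I)$. As $\Theta$ commutes with
$\Hom_{\Bo}$,
\begin{equation}\label{transport}
\Theta(I^*/B)\cong(\nu I)^*/B,\qquad\Theta(O(I)/B)\cong O(\nu I)/B.
\end{equation}

\begin{lemma}\label{key}
Let $I$ be a regular ideal with $O(I)\neq B$, and let $C=\rann(O(I)/B)$. Then
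there is a prime $P\supseteq C\supseteq I$ such that
\[
F^1_P(B)\ne0\qquad\text{and}\qquad C\not\subseteq\nu P.
\]
In particular $\nu C\ne C$.
\end{lemma}

\begin{proof}
Write $T=O(I)$, a subring of $Q$ containing $B$. The ideal
$C=\{b\in B:Tb\subseteq B\}$ is proper, contains $I$, and satisfies
$TC\subseteq C$. By Lemma~\ref{ass}, choose a prime $P\supseteq C$ with
$F^0_P(B/C)\neq0$. This prime is regular, so \eqref{ext1} gives
\begin{equation}\label{nonzero}
F^1_P(C)\cong F_P^0(Q/C)\supseteq F^0_P(B/C)\ne0.
\end{equation}
The left module $T/B\subseteq I^*/B$ is finitely generated, say by
$t_1,\dots,t_r$. The map $b\mapsto(t_1b,\dots,t_rb)$ embeds the right module
$B/C$ in $(Q/B)^r$. Hence $F^1_P(B)\cong F^0_P(Q/B)\ne0$.

Suppose that $C\subseteq\nu P$. Then $CP^*\subseteq B$ by \eqref{star}. Moreover
$TCP^*\subseteq CP^*\subseteq B$, so $CP^*\subseteq C$. Let $c\in C$. Under
\eqref{ext1}, the map on $\Ext^1_{\Bo}(B/P,-)$ induced by $B\to C$,
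$b\mapsto cb$, is
\[
P^*/B\longrightarrow\{q:qP\subseteq C\}/C,\qquad q+B\longmapsto cq+C.
\]
It is zero because $CP^*\subseteq C$. By Corollary~\ref{rex}(2), $F^1_P(C)=0$.
This contradicts \eqref{nonzero}, so $C\not\subseteq\nu P$. Since
$\nu C\subseteq\nu P$, we have $\nu C\neq C$.
\end{proof}

\begin{theorem}\label{stable}
If $I$ is a regular ideal with $\nu I=I$, then $O(I)=B$.
\end{theorem}

\begin{proof}
By \eqref{ann} and \eqref{transport}, $\nu$ fixes $\rann(O(I)/B)$. Apply
Lemma~\ref{key}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}(1) and (2)]
(1) Let $P_1,\dots,P_m$ be the minimal primes of the semiprime ring $B$. Let
$z_1,\dots,z_m$ be the corresponding primitive central idempotents of $Q$, so
that
\[
I_j:=B\cap Qz_j=\bigcap_{l\ne j}P_l.
\]
The ideal $I=\sum_jI_j$ lies in no $P_j$, so it is regular. Since $\nu$ permutes
the $P_j$, we have $\nu I=I$. Now $z_jI=I_j\subseteq I$, so $z_j\in O(I)=B$ by
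Theorem~\ref{stable}. Hence $B=\prod_jBz_j\cong\prod_jB/P_j$.

(2) Here $\nu$ is the identity. Theorem~\ref{stable}, applied to $B$ and $\Bo$,
shows that the left and right orders of every regular ideal equal $B$. This is
the standard criterion for each prime factor to be a maximal order
\cite[5.1.4]{MR}.
\end{proof}

\section{Artin--Schelter regular algebras}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $R$ be noetherian and AS regular. By Theorem~\ref{rrz}, the preceding
results apply to $B=R$. A connected graded algebra has no nontrivial
idempotents, so $R$ is prime by Theorem~\ref{C}(1).

We pass from prime to domain by the usual rank argument (cf.\ \cite{Wa}). Every
finitely generated right $R$-module $M$ has a finite resolution by finitely
generated free modules. To see this, filter $R$ by degree, give $M$ a good
filtration, and lift the minimal graded free resolution of
$\operatorname{gr}M$. Let $\rho(M)\in\mathbb Z$ be the alternating sum of the
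ranks in such a resolution. Every additive function $\ell$ on finitely generated
modules then satisfies
\begin{equation}\label{euler}
\ell(M)=\rho(M)\,\ell(R).
\end{equation}
Taking $\ell(M)=\len_Q(M\otimes_RQ)$ gives
$\rho(M)=\len_Q(M\otimes_RQ)/\len_Q(Q)$. For a uniform right ideal $M$ the
numerator is $1$. Hence $\len_Q(Q)=1$, so $Q$ is a division ring and $R$ is a
domain.

Now suppose that $O(I)\ne R$ for some nonzero ideal $I$. Take $C$ and $P$ as in
Lemma~\ref{key}. By Corollary~\ref{rex}(1), the function
\[
\ell(M)=\len_KF^0_P(M)-\len_KF^1_P(M)
\]
is additive. Since $P\neq0$, we have $\rho(R/P)=0$, and so $\ell(R/P)=0$ by
\eqref{euler}. But $F^0_P(R/P)=K\neq0$. Hence $F^1_P(R/P)\neq0$.

Right exactness of $F^1_P$ gives $F^1_P(R/P)\cong V^1/PV^1$. If
$P\not\subseteq\nu P$, then $P$ contains an element that is regular modulo
$\nu P$, and $PV^1=V^1$ by Lemma~\ref{torsion}. This is impossible, so
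$C\subseteq P\subseteq\nu P$, contradicting Lemma~\ref{key}. Thus $O(I)=R$ for
all nonzero ideals $I$. The same holds for $\Ro$, so $R$ is a maximal order.
\end{proof}

\section{Idempotents}

\begin{theorem}\label{idem}
Let $B$ be a prime noetherian twisted Calabi--Yau algebra and $e\ne0$ an
idempotent. Put $A=eBe$ and $I=BeB$, and let $I'$ be either $\nu I$ or
$\nu^{-1}I$. The natural map $\varphi\colon B\to\End_{\Ao}(Be)$ is injective,
and the following are equivalent.
\begin{enumerate}
\item[(a)] $\varphi$ is bijective.
\item[(b)] $\Ext^1_{\Bo}(B/I,B)=0$.
\item[(c)] The natural map $eB\to\Hom_{\Ao}(Be,A)$ is bijective.
\item[(d)] $\Ext^1_{\Bo}\bigl(e(B/I'),B\bigr)=0$.
\end{enumerate}
\end{theorem}

The equivalence of (a) and (b) is a formal fact about idempotents
(cf.\ \cite{Bu}). The point is that the seemingly weaker conditions (c) and (d)
suffice. If $\nu I=I$ then $e(B/I')=0$, so Theorem~\ref{C}(3) follows at once.

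\begin{proof}
The ideal $I$ is nonzero, hence regular. Let $L$ be the kernel of the
multiplication map $Be\otimes_AeB\to I$. This map becomes bijective after right
multiplication by $e$, so $Le=0$ and $LI=0$. Hence $\Hom_{\Bo}(L,B)=0$. Since
$Be=\Hom_{\Bo}(eB,B)$, adjunction gives isomorphisms of left $B$-modules
\[
\End_{\Ao}(Be)\cong\Hom_{\Bo}(Be\otimes_AeB,B)\cong\Hom_{\Bo}(I,B)\cong I^*.
\]
They identify $\varphi$ with the inclusion $B\subseteq I^*$, and the map in (c)
with the inclusion $eB\subseteq eI^*$. In particular $\varphi$ is injective. By
\eqref{ext1}, the group in (b) is $I^*/B$ and the group in (d) is
$((I')^*/B)e$. Thus
\[
\text{(a)}\Leftrightarrow\text{(b)}\Leftrightarrow I^*=B,\qquad
\text{(c)}\Leftrightarrow eI^*\subseteq B,\qquad
\text{(d)}\Leftrightarrow (I')^*e\subseteq B.
\]
Put $C=\rann(I^*/B)$. By \eqref{ann} and \eqref{transport},
\begin{equation}\label{cond}
\rann\bigl((\nu^{\pm1}I)^*/B\bigr)=\nu^{\pm1}C.
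\end{equation}
If $I^*=B$, then (c) holds, and $(I')^*=B$ by \eqref{cond}, so (d) holds.

Suppose that (c) holds. Then $II^*=BeI^*\subseteq B$. By \eqref{star} applied to
$\nu^{-1}I$, we get $I^*\subseteq(\nu^{-1}I)^*$. So $\nu^{-1}C\subseteq C$ by
\eqref{cond}.

Suppose that (d) holds. Then $(I')^*I=(I')^*eB\subseteq B$, that is,
$(I')^*\subseteq I^*$. So $C\subseteq\nu C$ or $C\subseteq\nu^{-1}C$ by
\eqref{cond}.

In both cases $C\subseteq\tau C$ for some $\tau\in\{\nu,\nu^{-1}\}$. The chain
$C\subseteq\tau C\subseteq\tau^2C\subseteq\cdots$ stabilizes and $\tau$ is
bijective, so $\nu C=C$. Since $I^2=I$, we have $I^*I=(I^*I)I\subseteq I$, and
so $I^*=O(I)$. Lemma~\ref{key} now shows that $I^*=B$.
\end{proof}

\section{Hopf actions}

\begin{proof}[Proof of Theorem~\ref{A}]
By Theorem~\ref{B}, $R$ is a domain. Put $B=R\#H$ and $I=BeB$, and write $rh$ for
$r\#h$. Let $\mathsf S$ be the antipode. Then
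\begin{equation}\label{comm}
hr=\sum(h_1\cdot r)h_2,\qquad rh=\sum h_2\,(\mathsf S^{-1}(h_1)\cdot r),
\end{equation}
and multiplication identifies $B$ with both $R\otimes H$ and $H\otimes R$. So $B$
is noetherian. It is skew Calabi--Yau by Theorem~\ref{rrz}.

\smallskip
\emph{Step 1: $B$ is prime.} By Theorem~\ref{C}(1), it suffices to show that $B$
has no nontrivial central idempotent. The same reduction is used in the PI case
in \cite{LZ}.

Let $z$ be a central idempotent. Its degree zero part $z_0$ is also a central
idempotent. The idempotents $z(1-z_0)$ and $z_0(1-z)$ lie in $B_{>0}$, so they
vanish. Hence $z=z_0\in H$. Replacing $z$ by $1-z$ if necessary, assume that
$\varepsilon(z)=0$.

By \eqref{comm}, centrality gives $\sum(z_1\cdot r)\otimes z_2=r\otimes z$ for
all $r\in R$, in Sweedler notation. So $z$ acts on $R\otimes W$ as $1\otimes z$
for every $H$-module $W$. By induction, starting from $W=k$, the element $z$
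annihilates $\mathbb T=\bigoplus_{m\ge0}R^{\otimes m}$.

The annihilator of $\mathbb T$ in $H$ kills $k$ and $\mathbb T\otimes\mathbb T$,
so it is a bi-ideal. A bi-ideal of a finite-dimensional Hopf algebra is a Hopf
ideal (see \cite{PQ}). This one kills $R$, so it is zero by inner faithfulness.
Thus $z=0$.

Theorem~\ref{idem} therefore applies to $B$ and $e$. It remains to translate its
four conditions.

\smallskip
\emph{Step 2: $(1)\Leftrightarrow$ {\rm(a)} and $(3)\Leftrightarrow$ {\rm(c)}.}
The maps $r\mapsto re$ and $r\mapsto er$ identify $R$ with $Be$ and with $eB$. We
have $h(re)=(h\cdot r)e$, so $eBe=R^He\cong R^H$. Under these identifications,
$B\to\End_{\Ao}(Be)$ is the Auslander map, which is therefore injective. Since
$(er)(se)=(e\cdot(rs))e$, the map in (c) is the map in (3).

\smallskip
\emph{Step 3: $(2)\Leftrightarrow$ {\rm(b)}.} We recall the standard argument
that $R\subseteq B$ is a Frobenius extension. Choose $0\ne\lambda\in H^*$ with
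$\sum h_1\lambda(h_2)=\lambda(h)1$. The form $(h,h')\mapsto\lambda(hh')$ is
nondegenerate. Define $\pi\colon B\to R$ by $\pi(rh)=\lambda(h)r$. By
\eqref{comm}, $\pi(rhr')=\lambda(h)rr'$. Hence $b\mapsto\pi(b\,-)$ is an
isomorphism of right $B$-modules $B\to\Hom_{\Ro}(B,R)$. Since $B$ is free over
$R$, it follows that
\[
\Ext^i_{\Bo}(B/I,B)\cong\Ext^i_{\Ro}(B/I,R)\qquad\text{for all }i.
\]
For $i=0$ this group vanishes because $B$ is prime. So (2) is equivalent to (b).

\smallskip
\emph{Step 4: $(4)\Leftrightarrow$ {\rm(d)}.} For a character $\chi$ of $H$, let
$e_\chi\in H$ be the primitive central idempotent with
$he_\chi=\chi(h)e_\chi$. Thus $e=e_\varepsilon$. The winding automorphism $\Xi$
of Theorem~\ref{rrz} satisfies $\varepsilon\circ\Xi^{\pm1}=\hdet^{\pm1}$, so
$\Xi^{\mp1}(e)=e_{\hdet^{\pm1}}$. A semisimple algebra is symmetric, so $\mu_H$
is inner and fixes each $e_\chi$. By Theorem~\ref{rrz}, the ideal
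\[
I'=Be_{\delta^{-1}}B
\]
is therefore one of $\nu I$ and $\nu^{-1}I$.

By \eqref{comm}, $erh=e\,(\mathsf S^{-1}(h)\cdot r)$. The element $er$ lies in
$eBe_\chi$ if and only if $erh=\chi(h)er$ for all $h$, that is, if and only if
$r\in R^{\chi^{-1}}$. Thus $eBe_{\delta^{-1}}=eR^\delta$, the product being
taken in $B$. In particular $R^\delta\ne0$, because $B$ is prime. Since $B=HR$,
we get $eI'=eR^\delta R$, and so
\[
e(B/I')\cong R/R^\delta R
\]
as right $R$-modules. Let $Q(R)$ be the quotient division ring of $R$. Using the
isomorphism $B\cong\Hom_{\Ro}(B,R)$ again,
\[
\Ext^1_{\Bo}\bigl(e(B/I'),B\bigr)\cong\Ext^1_{\Ro}(R/R^\delta R,R)
\cong\{q\in Q(R):qR^\delta\subseteq R\}/R.
\]
So (4) is equivalent to (d), and (1)--(4) are equivalent by
Theorem~\ref{idem}.

Finally, if $\hdet$ is trivial then $1\in R^\delta$, so (4) holds.
\end{proof}

\begin{remark}
Part of Theorem~\ref{A} holds without a grading. Le Meur \cite{LM} proved that
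$R\#H$ is skew Calabi--Yau whenever $R$ and $H$ are. So let a semisimple Hopf
algebra $H$ act in any way on a noetherian skew Calabi--Yau algebra $R$, for
example on the enveloping algebra of a finite-dimensional Lie algebra. By
Theorem~\ref{C}, $R\#H$ is a finite product of prime rings. If it has no
nontrivial central idempotents, then Steps 2 and 3 apply unchanged, and
conditions (1)--(3) are equivalent.
\end{remark}

The criterion in \cite[Theorem 0.2]{BHZ1} assumes only finite injective
dimension. Theorem~\ref{A} cannot be extended that far, even for commutative
rings.

\begin{example}
Let $\operatorname{char}k\ne2$ and $R=k[x,y,z]/(xy)$, a Gorenstein algebra of
dimension two. Let $G$ be generated by $(x,y,z)\mapsto(-x,-y,z)$. This map has
determinant one and fixes $xy$, so its homological determinant is trivial. As an
$R^G$-module,
\[
R=R^G\oplus x\,k[x^2,z]\oplus y\,k[y^2,z].
\]
So $\End_{R^G}(R)$ has dimension at least three in degree zero, whereas $R\#kG$
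has dimension two in degree zero. The Auslander map is not surjective.
\end{example}

\end{document}
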